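\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\rh}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ep}{\epsilon}
\newcommand{\ga}{\gamma}
\DeclareMathOperator{\Cp}{Cap}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Rectifiability of elliptic measures]{Rectifiability of elliptic measures for quasilinear elliptic PDE in space}
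\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mu_f$ be the measure associated with a positive solution to an equation of $p$-Laplace type that vanishes on part of the boundary of an open set in $\R^n$. Akman, Lewis, and Vogel proved that $\mu_f$ is concentrated on a set of $\sigma$-finite $\rh^{n-1}$ measure if $p>n$, or if $p=n$ and the boundary is uniformly fat. We prove that for $p>n$ all of $\mu_f$, its singular part included, is concentrated on the image of one Lipschitz map from $\R^{n-1}$ into $\R^n$. For uniformly fat boundaries and $n\ge3$ we obtain the same conclusion for $p=n$ and for an interval of exponents below $n$.

Examples show that $p>n$ is the exact range for arbitrary open sets, and that the conclusion fails for uniformly fat boundaries when $p=n=2$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the geometry of the measure that a positive solution to an equation of $p$-Laplace type induces on the part of the boundary where it vanishes. Let $n\ge2$ and $1<p<\infty$. Let $f:\R^n\to[0,\infty)$ satisfy $f(0)=0$ and, for some $c_*\ge1$,
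\begin{equation}\label{f}
\begin{array}{l}
a)\ f(t\eta)=t^pf(\eta)>0\ \text{ for } t>0,\ \eta\ne0,\\[2pt]
b)\ f\in C^2(\R^n\setminus\{0\}),\\[2pt]
c)\ c_*^{-1}|\xi|^2\le\langle D^2f(\eta)\xi,\xi\rangle\le c_*|\xi|^2\ \text{ for } 1/2<|\eta|<1,\ \xi\in\R^n.
\end{array}
\end{equation}
The model is $f(\eta)=|\eta|^p$, but no symmetry of $f$ is assumed.

Let $O\subset\R^n$ be open, $\hat z\in\partial O$, and $0<\rho<\infty$. Suppose that $u\in W^{1,p}(O\cap B(\hat z,\rho))$ is a positive weak solution to
\begin{equation}\label{pde}
\nabla\cdot Df(\nabla u)=0
\end{equation}
which tends to zero at every point of $\partial O\cap B(\hat z,\rho)$. Its extension by zero is a subsolution in $B(\hat z,\rho)$. Hence there is a positive Radon measure $\mu_f$ on this ball, carried by $\partial O$, with
\begin{equation}\label{mu}
\int\langle Df(\nabla u),\nabla\phi\rangle\,dx=-\int\phi\,d\mu_f\qquad\text{for }\phi\in C_0^\infty(B(\hat z,\rho)).
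\end{equation}
For $E$ compact in an open set $\Omega$, let $\Cp_q(E,\Omega)$ be the infimum of $\int|\nabla\phi|^qdx$ over $\phi\in C_0^\infty(\Omega)$ with $\phi\ge1$ on $E$. We call the boundary \emph{uniformly fat with constant $\beta>0$} if, for some $r_0>0$,
\begin{equation}\label{fat}
\Cp_n(\partial O\cap\bar B(x,r),B(x,2r))\ge\beta\qquad\text{for } x\in\partial O\cap B(\hat z,\rho),\ 0<r\le r_0 .
\end{equation}

When $f(\eta)=|\eta|^2$ and $u$ is a Green's function, $\mu_f$ is a multiple of harmonic measure. The following theorem is due to Makarov \cite{M85} for simply connected domains. The general case was proved by Wolff \cite{W93}, after Jones and Wolff \cite{JW88} had bounded the dimension by one.

\begin{thmx}[Makarov, Wolff]
The harmonic measure of a planar domain is concentrated on a set of $\sigma$-finite $\rh^1$ measure.
\end{thmx}

In space the dimension of harmonic measure can exceed $n-1$ \cite{W95}. The same can happen for $f(\eta)=|\eta|^p$ with $p$ near $2$ \cite{LNV13}. For this $f$, $\sigma$-finiteness was proved by Lewis \cite{L15} in simply connected planar domains when $p>2$, and by Lewis, Nystr\"om, and Vogel \cite{LNV13} in sufficiently flat Reifenberg domains when $p\ge n$. The result closest to ours was proved in \cite{ALV15} for the $p$-Laplacian and in \cite{ALV17} for general $f$.

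\begin{thmx}[Akman, Lewis, Vogel]\label{ALV}
If $p>n$, or if $p=n$ and the boundary is uniformly fat, then $\mu_f$ is concentrated on a set of $\sigma$-finite $\rh^{n-1}$ measure.
\end{thmx}

Theorem \ref{ALV} bounds the size of a set that carries $\mu_f$ but says nothing of its shape. A measure is \emph{$(n-1)$-rectifiable} in the sense of Federer if it is concentrated on countably many Lipschitz images of $\R^{n-1}$. An additional $\rh^{n-1}$ null set is not allowed, so this is a real restriction even for singular measures \cite{MM88}. Measures carried by rectifiable curves were characterized by Badger and Schul \cite{BS17}. In higher dimensions, criteria involving covering numbers or dimension appear in \cite{BS25,BK24}. Rectifiability theorems for harmonic and $p$-harmonic measure, such as those in \cite{AHM16,HLMN17}, assume some form of absolute continuity with respect to $\rh^{n-1}$. We make no such assumption, and $\mu_f$ can indeed have dimension less than $n-1$ when $p\ge n$ \cite{LNV13,ALV17}.

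\begin{theorem}\label{main}
Let $f,O,u,\mu_f$ be as in \eqref{f}--\eqref{mu}. Assume that one of the following holds.
\begin{itemize}
\item[(a)] $p>n$.
\item[(b)] $n\ge3$, the boundary is uniformly fat with constant $\beta$, and $n-\delta_0\le p\le n$, where $\delta_0=\delta_0(n,c_*,\beta)>0$ is sufficiently small.
\end{itemize}
Then there is a Lipschitz map $\Phi:\R^{n-1}\to\R^n$ with $\mu_f(\R^n\setminus\Phi(\R^{n-1}))=0$.
\end{theorem}

A Lipschitz image of $\R^{n-1}$ has $\sigma$-finite Hausdorff and packing measure in dimension $n-1$. So Theorem \ref{main} strengthens Theorem \ref{ALV} in every case except $p=n=2$, and it also reaches exponents below $n$. Our second theorem shows that this exception is necessary, and that the range in (a) cannot be enlarged.

\begin{theorem}\label{examples}
\begin{itemize}
\item[(i)] For $1<p\le n$ there is a Cantor set $\mathcal C$, with $0\in\mathcal C\subset B(0,n)$, which has the following property. For every $f$ as in \eqref{f}, equation \eqref{pde} has a positive solution in $B(0,n)\setminus\mathcal C$, vanishing continuously on $\mathcal C$, whose measure $\mu_f$ is nonzero and gives no mass to any Lipschitz image of $\R^{n-1}$.
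\item[(ii)] For $p=n=2$ and $f(\eta)=|\eta|^2$ there is an example with uniformly fat boundary in which $\mu_f$ is nonzero and gives no mass to any Lipschitz image of $\R$.
\end{itemize}
\end{theorem}

\begin{remark}
It was conjectured in \cite{ALV15} that $p$-harmonic measure has dimension at most $n-1$ for all $p\ge p_0$, with some $p_0<n$. Part (b) gives this for uniformly fat boundaries, with $p_0$ depending on $\beta$. We do not determine the best value of $\delta_0$.
\end{remark}

Section \ref{prelim} collects known estimates. In section \ref{sub} we identify the remainder in the subsolution inequality for $\log f(\nabla u)$. In section \ref{reg} we use it to estimate how often $u$ fails to be nearly affine. Theorem \ref{main} is proved in section \ref{proof1}, after a proposition on Lipschitz images. Theorem \ref{examples} is proved in section \ref{proof2}.

The idea of the proof is to follow a flow line of $Df(\nabla u)$ to the boundary and cut it each time $\nabla u$ changes appreciably. Between two cuts, a truncated cone misses the boundary. For almost every flow line, a small negative power of the density of $\mu_f$ is summable over the cuts. The growth of the density leaves enough room in $\R^{n-1}$ to assemble the resulting pieces of Lipschitz graphs into one surface.

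The matrix computation in section \ref{sub} is that of \cite{ALV17}, with the remainder retained. The construction in Lemma \ref{cutoff} is modeled on the $\ep$-approximation of harmonic functions \cite{D80,HMM16}. As in \cite{BS25}, Lipschitz maps are obtained as limits of inverses of expanding maps on finite sets. To build these we use Brenier's theorem \cite{B91} and Minty's observation that the identity plus a monotone map is expanding. The set in Theorem \ref{examples}(i) adapts a construction of Guill\'en-Mola \cite{G26} for linear equations. Part (ii) follows at once from classical results.

\section{Notation and Preliminary Lemmas}\label{prelim}

We write $m=n-1$ and $\mu=\mu_f$. The distance between two sets is $d(E,F)$, and $|E|$ is Lebesgue measure.

In sections \ref{prelim}--\ref{proof1} we are in case (a) or case (b) of Theorem \ref{main}. In case (b) we assume from the start that $n-\delta_1\le p\le n$, where $\delta_1=\delta_1(n,\beta)\le1/2$ is fixed in Lemmas \ref{boundary} and \ref{nonflat}. Thus $p>2$ in both cases. A constant is \emph{structural} if it depends only on $n,c_*,p$ in case (a), and only on $n,c_*,\beta$ in case (b). The letter $c\ge1$ denotes structural constants, and $\approx$ means comparability with such constants. The letter $C$ is used when other dependence is allowed. By \eqref{f} we have $f(\eta)\approx|\eta|^p$, $|Df(\eta)|\approx|\eta|^{p-1}$, and
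\begin{equation}\label{euler}
\langle D^2f(\eta)\xi,\xi\rangle\approx|\eta|^{p-2}|\xi|^2,\quad \langle Df(\eta),\eta\rangle=pf(\eta),\quad D^2f(\eta)\eta=(p-1)Df(\eta).
\end{equation}

We study $\mu$ near an arbitrary point of $\partial O\cap B(\hat z,\rho)$. After a translation and a dilation this point is the origin, and
\begin{equation}\label{local}
0\in\partial O,\qquad B(0,2R)\subset B(\hat z,\rho),\qquad r_0\ge R\ \text{ in case (b)}.
\end{equation}
Here $R$ is a large constant, chosen after all the others. For $y\in O\cap B(0,R)$ put
\[
d(y)=d(y,\partial O),\qquad g(y)=u(y)/d(y),\qquad X(y)=Df(\nabla u(y)).
\]
Set $X=0$ off $O$, and let $O^*=\{y\in O\cap B(0,R):\nabla u(y)\ne0\}$. Integrals involving second derivatives of $u$ are always restricted to $O^*$.

The first lemma contains the standard interior estimates; see \cite{Se64,T84} and \cite[section 2]{ALV17}. Their constants stay bounded when $p$ ranges over a compact subset of $(2,\infty)$.

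\begin{lemma}\label{interior}
We have $u\in W^{2,2}_{\rm loc}(O^*)$. There are structural constants $c_1\ge1$ and $\alpha>0$ such that, if $B(z,r)\subset O\cap B(0,R)$ and $x,y\in B(z,r/2)$, then
\[
u(x)\approx u(z),\qquad|\nabla u(x)|\le c_1\frac{u(z)}r,\qquad|\nabla u(x)-\nabla u(y)|\le c\,\frac{u(z)}r\Big(\frac{|x-y|}r\Big)^\alpha,
\]
and
\[
\int_{B(z,r/2)}|\nabla u|^{p-2}|D^2u|^2dx\le c\,r^{n-p-2}u(z)^p .
\]
\end{lemma}

In particular $|\nabla u|\le c_1g$ in $O\cap B(0,R/4)$.

\begin{lemma}\label{boundary}
\begin{itemize}
\item[(i)] $\int_{O\cap B(0,R/4)}g^p\,dx<\infty$.
\item[(ii)] There is $C$ such that $\max_{\bar B(x,r)}u^{p-1}\le Cr^{p-n}\mu(B(x,2r))$ for all $x\in\partial O\cap B(0,1)$ and $0<r\le1$.
\item[(iii)] In case (b) there is $c_0=c_0(n,\beta)>1$ such that $\partial O$ meets $\bar B(x,r)\setminus B(x,r/c_0)$ for all $x\in\partial O\cap B(0,R)$ and $0<r\le R$.
\end{itemize}
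\end{lemma}

\begin{proof}
A closed set $F$ is uniformly $q$-fat if $r^{q-n}\Cp_q(F\cap\bar B(x,r),B(x,2r))$ has a positive lower bound for $x\in F$, $r>0$. Let $F=\R^n\setminus(O\cap B(0,R))$. If $p>n$, then $F$ is uniformly $p$-fat because points have positive capacity. In case (b), let $x\in F$. Either $F\cap B(x,r)$ contains a ball of radius $r/4$, or $B(x,r/2)$ lies in $B(0,R)$ and meets $\partial O$. So $F$ is uniformly $n$-fat, with a constant depending on $n,\beta$. By \cite[Theorem 1]{L88} it is uniformly $p$-fat if $\delta_1(n,\beta)$ is small.

By \cite[Theorem 2]{L88}, Hardy's inequality $\int|\psi|^pd(\cdot,F)^{-p}dx\le C\int|\nabla\psi|^pdx$ therefore holds for $\psi\in W^{1,p}_0(\R^n\setminus F)$. Applying it to $u$ times a cutoff function gives (i).

For (ii) we use the argument of \cite{EL91}. Let $h\ge u$ solve \eqref{pde} in $B(x,2r)$ with boundary values $u$, and put $H=\min_{\bar B(x,r)}h$. By Harnack's inequality $u\le CH$ in $B(x,r)$. Uniform $p$-fatness gives the boundary estimate $\max_{B(x,\theta r)}u\le C\theta^{\alpha'}\max_{B(x,r)}u$ for some $\alpha'>0$; see \cite{GZ77} and \cite[Chapter 6]{HKM06}. So for a fixed small $\theta$, the function $\psi=\min\{h-u,H/2\}$ equals $H/2$ on $B(x,\theta r)$. Since $p\ge2$,
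\[
H^pr^{n-p}\le C\int|\nabla\psi|^pdx\le C\int\langle Df(\nabla h)-Df(\nabla u),\nabla\psi\rangle dx=C\int\psi\,d\mu\le CH\mu(B(x,2r)).
\]
This proves (ii). Finally, (iii) follows from \eqref{fat}, since $\Cp_n(\bar B(x,r/c_0),B(x,2r))$ is a dimensional multiple of $(\log2c_0)^{1-n}$.
\end{proof}

\section{Subsolution estimate}\label{sub}

In $O^*$ put
\[
\cB=D^2f(\nabla u),\quad L\zeta=\nabla\cdot(\cB\nabla\zeta),\quad|\xi|_{\cB}^2=\langle\cB\xi,\xi\rangle,\quad v=\frac1p\log f(\nabla u),\quad Y=\frac{X}{f(\nabla u)} .
\]
Differentiating \eqref{pde} gives $Lu_{x_i}=0$ weakly in $O^*$. Given $\Psi\in C^2(\R^n\setminus\{0\})$, test these equations with $\varphi\,\Psi_{\eta_i}(\nabla u)$ and sum over $i$. The result is
\begin{equation}\label{chain}
L(\Psi(\nabla u))=\tr\big(D^2\Psi(\nabla u)\,D^2u\;\cB\,D^2u\big)\quad\text{weakly in }O^*.
\end{equation}
Bounded $W^{1,2}$ functions with compact support in $O^*$ are admissible as test functions in \eqref{chain}.

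Let $DY=(\partial_jY_i)$, and define
\[
P=DY\ \text{ in case (a)},\qquad P=DY-\tfrac1n(\nabla\cdot Y)I\ \text{ in case (b)}.
\]
In case (b) we have, in the sense of distributions and for any vector field $Y$,
\begin{equation}\label{codazzi}
\sum_{i}\partial_iP_{ij}=\frac{n-1}n\,\partial_j(\nabla\cdot Y).
\end{equation}

\begin{lemma}\label{subsol}
Almost everywhere in $O^*$ we have $|DY|\approx|\nabla u|^{-2}|D^2u|$ and
\[
Lv\ge c^{-1}|\nabla u|^p|P|^2-c\,(n-p)^+|\nabla v|_{\cB}^2 .
\]
\end{lemma}

\begin{proof}
Write $f$ for $f(\nabla u)$. Let $E=\cB^{1/2}D^2u\,\cB^{1/2}$, which is symmetric and has trace zero by \eqref{pde}. Let $\zeta$ be the unit vector in the direction of $\cB^{1/2}\nabla u$, and put $J=I-\frac p{p-1}\zeta\otimes\zeta$. By \eqref{euler}, $X=(\frac{pf}{p-1})^{1/2}\cB^{1/2}\zeta$. Hence $D^2(\log f)(\nabla u)=f^{-1}\cB^{1/2}J\cB^{1/2}$, and by \eqref{chain}
\begin{equation}\label{three}
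f\,DY=\cB^{1/2}(JE)\cB^{-1/2},\qquad pf\,Lv=\tr(JE^2),\qquad p(p-1)f\,|\nabla v|_{\cB}^2=|E\zeta|^2 .
\end{equation}
The eigenvalues of $J$ are $1$ and $-1/(p-1)$, so the first assertion follows.

In an orthonormal basis beginning with $\zeta$, write
\[
E=\begin{pmatrix}a&b^t\\ b&E_0-\frac a{n-1}I\end{pmatrix},\qquad\tr E_0=0 .
\]
With $\kappa=\frac1{n-1}-\frac1{p-1}$ we find
\[
\tr(JE^2)=\kappa a^2+\frac{p-2}{p-1}|b|^2+|E_0|^2,\qquad JE+\frac a{n-1}I=\begin{pmatrix}\kappa a&-\frac1{p-1}b^t\\ b&E_0\end{pmatrix}.
\]
In case (a), $\kappa>0$ and so $\tr(JE^2)\ge c^{-1}|E|^2$. In case (b), $p\ge5/2$ and $|\kappa|\le n-p$, so
\[
\tr(JE^2)\ge\tfrac16\big|JE+\tfrac a{n-1}I\big|^2-2(n-p)a^2 .
\]
The norm on the right is at least that of the trace free part of $JE$, and $a^2\le|E\zeta|^2$. The lemma now follows from \eqref{three}.
\end{proof}

\section{Weighted Regularity Results}\label{reg}

Decompose $O$ into closed Whitney cubes $W$ with disjoint interiors and centers $y_W$, so that
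\[
d(y_W)/(1000c_1)\le\diam W\le d(y_W)/(100c_1).
\]
Only cubes in $B(0,R/4)$ will be used. Let $u_W,d_W,g_W$ be the values of $u,d,g$ at $y_W$.

Let $K\ge100$ be a parameter. \emph{The constants $c$ do not depend on $K$.} If $e_W=\nabla u(y_W)\ne0$, put $r_W=u_W/|e_W|$, $l_W(z)=u_W+\langle e_W,z-y_W\rangle$, and
\[
D_W=\bar B(y_W,Kr_W)\cap\{l_W\ge u_W/K\},\qquad D_W'=B(y_W,Kr_W/4)\cap\{l_W>2u_W/K\}.
\]
We call $W$ \emph{flat} if $e_W\ne0$, $D_W\subset O\cap B(0,R)$, and $|\nabla u-e_W|\le K^{-3}|e_W|$ on $D_W$.

Suppose $W$ is flat. Then $W\subset B(y_W,r_W/100)\subset D_W'$, and $|u-l_W|\le l_W/K$ on $D_W$. For $z\in D_W'$, the ball $B(z,l_W(z)/(2|e_W|))$ lies in $D_W$. Therefore
\begin{equation}\label{flat}
c^{-1}|e_W|\le g(z)\le4|\nabla u(z)|,\qquad\int_{B(z,d(z)/c)}|D^2u|^2dx\le cK^{-6}|e_W|^2d(z)^{n-2}
\end{equation}
for $z\in D_W'$. The last estimate is Caccioppoli's inequality for the components of $\nabla u-e_W$, which solve $L\zeta=0$.

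For every cube define $M_W=g_W^{p-1}d_W^{n-1}$ and
\[
h_W=\frac{u_W}{g_W^2}\int_W|\nabla u|^{p-2}|D^2u|^2dx,\qquad b_W=\frac{u_W}{g_W^2}\int_W|\nabla u|^{p+2}|P|^2dx .
\]
Put $a_W=h_W$ if $W$ is flat, and $a_W=M_W$ otherwise. By Lemmas \ref{interior} and \ref{subsol},
\begin{equation}\label{order}
b_W\le c\,h_W,\qquad h_W\le c\,a_W,\qquad a_W\le c\,M_W .
\end{equation}

The next two lemmas bound $a_W$ in terms of nearby cubes. Let
\[
\Lambda(W,W')=\max\Big\{\frac{|y_W-y_{W'}|}{d_W},\frac{u_W}{u_{W'}},\frac{u_{W'}}{u_W}\Big\},\qquad\cN_k(W)=\Big\{W':\Lambda(W,W')\le k,\ d_{W'}\ge\frac{d_W}k\Big\}.
\]
In case (a) put $\sigma=\min\{1/2,p-n\}$. In case (b) fix $\sigma=\sigma(n,\beta)\in(0,1/2]$ with $(10c_0)^{2\sigma}<2$. Define
\[
\cK(W,W')=\Lambda(W,W')^{-n-3}(d_{W'}/d_W)^\sigma\ \text{ if } d_{W'}\le d_W,\qquad\cK(W,W')=0\ \text{ otherwise}.
\]

\begin{lemma}\label{nonflat}
In case (b) assume $\delta_1\le\sigma$. Given $\tau>0$, there is $k$, depending only on $K$, $\tau$, and the structure, such that
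\[
M_W\le\sum_{W'\in\cN_k(W)}\big(k\,b_{W'}+\tau\,\cK(W,W')\,a_{W'}\big)
\]
whenever $W$ is not flat and $B(y_W,k^2d_W)\subset B(0,R/4)$.
\end{lemma}

\begin{proof}
Suppose that for each large integer $k$ there is a counterexample $p_k,f_k,O_k,u_k,W_k$, with $p_k=p$ in case (a). The statement is invariant under translations, dilations, and multiplication of $u$ by positive constants. So we may assume $y_{W_k}=0$ and $d_{W_k}=u_{W_k}=1$. Then
\begin{equation}\label{contra}
\sum_{W'\in\cN_k(W_k)}b_{W'}\le\frac1k,\qquad\sum_{W'\in\cN_k(W_k)}\cK(W_k,W')\,a_{W'}\le\frac1\tau .
\end{equation}
Pass to a subsequence along which $p_k\to p$, $f_k\to f$ in $C^1_{\rm loc}$, and $d(\cdot,\partial O_k)\to d(\cdot,Z)$ locally uniformly, where $Z$ is closed and $d(0,Z)=1$. The limit $f$ is strictly convex and homogeneous of degree $p$. In case (b), Lemma \ref{boundary}(iii) gives
\begin{equation}\label{perfect}
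Z\cap\bar B(x,r)\setminus B(x,r/c_0)\ne\emptyset\qquad\text{for all } x\in Z,\ r>0 .
\end{equation}
Let $\Omega$ be the component of $\R^n\setminus Z$ containing $0$. By Lemma \ref{interior} we may assume that $u_k\to U>0$ in $C^1_{\rm loc}(\Omega)$. The cubes meeting a given compact subset of $\Omega$ belong to $\cN_k(W_k)$ for large $k$.

We first identify $U$. By \eqref{contra}, $P_k\to0$ in $L^2_{\rm loc}(\Omega\cap\{\nabla U\ne0\})$. On this set $Y_k$ converges locally uniformly to $Y=Df(\nabla U)/f(\nabla U)$. Using \eqref{codazzi} in case (b), we conclude that on each component $Y=\lambda x+y_0$, where $\lambda\in\R$, and $\lambda=0$ in case (a). Since $|Y|\approx|\nabla U|^{-1}$, the gradient cannot vanish at a boundary point in $\Omega$ of such a component. So either $U\equiv1$, or $Y=\lambda x+y_0\ne0$ throughout $\Omega$.

Let $f^\circ(\xi)=\max\{\langle\xi,\eta\rangle:f(\eta)\le1\}$. By strict convexity, $f^\circ$ is $C^1$ away from the origin and its gradient is the maximizer. For $\xi=Df(\eta)/f(\eta)$ the maximizer is $f(\eta)^{-1/p}\eta$, and so $\eta=p\,D(\log f^\circ)(\xi)$. It follows that $U$ is the restriction to $\Omega$ of a function $\tilde U$ which is either affine (possibly constant) or, in case (b) only, of the form
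\begin{equation}\label{log}
\tilde U(x)=\text{const}+\frac p\lambda\log f^\circ(\lambda x+y_0),\qquad\lambda\ne0 .
\end{equation}
The set $\tilde\Omega=\{0<\tilde U<\infty\}$ is open and connected, and it contains $\Omega$.

We claim that $\Omega=\tilde\Omega$. Otherwise there is $w\in\partial\Omega\cap\tilde\Omega$. Choose $r<1/2$ with $\bar B(w,r)\subset\tilde\Omega$ and $\tilde U>5r|\nabla\tilde U|$ on $\bar B(w,r)$. Let $F\subset\Omega\cap B(w,r)$ be compact. For large $k$, the cubes $W'$ meeting $F$ are not flat, by \eqref{flat}. They also satisfy $d_{W'}\le1$ and $\Lambda(W_k,W')\le C$, with $C$ independent of $F$. So each contributes at least $C^{-1}d_{W'}^{\,n-p_k+\sigma}$ to the second sum in \eqref{contra}. Letting $k\to\infty$ and then exhausting $\Omega\cap B(w,r)$, we get
\begin{equation}\label{finiteint}
\int_{\Omega\cap B(w,r)}d(x,\partial\Omega)^{\sigma-p}\,dx<\infty .
\end{equation}
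In case (a) this is impossible, since $\sigma-p\le-n$ and so each of infinitely many Whitney cubes of $\Omega$ contributes at least a fixed amount.

In case (b), \eqref{perfect} holds with $\partial\Omega$ in place of $Z$ for radii at most $1$. Indeed, such an annulus centered on $\partial\Omega$ is connected, and it meets both $\Omega$ and $Z$. Apply this successively with the radii $s_j=(r/4)(10c_0)^{-j}$, starting from $w$. For each $j\ge1$ we obtain $2^j$ points $x\in\partial\Omega$ for which the balls $B(x,2s_j)$ are disjoint and lie in $B(w,r)$. For each of them, $\Omega\cap B(x,s_j)$ contains a path of diameter at least $s_j/2$. Since $2\sigma\le1$, the Whitney cubes $V$ of $\Omega$ along this path satisfy $\sum(\diam V)^{2\sigma}\ge(s_j/2)^{2\sigma}$. As $\sigma-p\le2\sigma-n$, the integral in \eqref{finiteint} is at least $c^{-1}2^js_j^{2\sigma}$, which tends to infinity. The claim is proved.

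Now $\tilde U$ is not constant, because $Z\ne\emptyset$. If \eqref{log} held with $\lambda>0$, then $Z$ would be bounded. If it held with $\lambda<0$, the pole would be an isolated point of $Z$. Both contradict \eqref{perfect}. So $\tilde U$ is affine and $\Omega$ is the half space $\{\tilde U>0\}$. But then $W_k$ is flat for large $k$, a contradiction.
\end{proof}

For a flat cube $W$, let $B_W\subset D_W'$ be the ball with center $y_W+\frac K8r_We_W/|e_W|$ and radius $Kr_W/16$.

\begin{lemma}\label{flatlemma}
If $W$ is flat and $B(y_W,2Kr_W)\subset B(0,R/4)$, then
\[
a_W\le cK^{-n-1}\sum_{W'\cap B_W\ne\emptyset}a_{W'}+C_K\sum_{W'\cap D_W'\ne\emptyset}b_{W'},
\]
where $C_K$ depends only on $K$ and the structure.
\end{lemma}

\begin{proof}
In case (a) we have $a_W\approx b_W$. In case (b), normalize so that $|e_W|=r_W=1$. Then $g\approx|\nabla u|\approx1$ on $D_W'$, and the shape of $D_W'$ depends only on $K$. Ne\v cas' inequality \cite{N66} states that on a bounded Lipschitz domain the $L^2$ distance of a function from the constants is bounded by a multiple of the $W^{-1,2}$ norm of its gradient. By \eqref{codazzi} there is therefore $\lambda\in\R$ with
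\[
\int_{D_W'}|DY-\lambda I|^2dx\le C_K\int_{D_W'}|P|^2dx .
\]
Using this on $W$ and then on $B_W$, we get
\[
a_W\le c\int_W|DY|^2dx\le cK^{-n}\int_{B_W}|DY|^2dx+C_K\int_{D_W'}|P|^2dx .
\]
Since $u\approx K$ on $B_W$, we have $\int_{B_W\cap W'}|DY|^2dx\le cK^{-1}h_{W'}$. Now use \eqref{order}.
\end{proof}

We next prove the main estimate. In it, $R_1\ge10$ is a structural constant which is fixed in the proof of Lemma \ref{cutoff}.

\begin{lemma}\label{weighted}
Let $K$ be sufficiently large. There are $\ga\in(0,\frac1{3n}]$ and $\delta_0>0$, depending only on $K$ and the structure, such that if $p\ge n-\delta_0$ and $R$ is large enough, then
\[
\sum_{W\subset B(0,R_1)}g_W^{-\ga}a_W<\infty\qquad\text{and}\qquad\sup_{t>0}\frac1t\int_{B(0,R_1)\cap\{0<u<t\}}g^{-\ga}|\nabla u|^pdx<\infty .
\]
\end{lemma}

\begin{proof}
Take $\phi\in C_0^\infty(B(0,2R_1))$ with $0\le\phi\le1$ and $\phi=1$ on $B(0,R_1)$. For $0<\ga\le\sigma/2$ and $t>0$, put
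\[
w_W=g_W^{-\ga}\min\{1,u_W/t\},\qquad\mathbf a=\sum_W\phi(y_W)^2w_Wa_W,\qquad\mathbf b=\sum_W\phi(y_W)^2w_Wb_W .
\]
In this proof $C$ is independent of $t$, while $c$ and $C_K$ are independent of both $t$ and $\ga$. By Lemma \ref{boundary}(i),
\begin{equation}\label{apriori}
\mathbf a\le\frac ct\int_{O\cap B(0,R/4)}g^{p-\ga}dx<\infty,\qquad\sum_Wd_Wg_W^{-\ga}M_W\le c\int_{O\cap B(0,R/4)}g^{p-1-\ga}dx\le C .
\end{equation}
By the second estimate and \eqref{order}, in the sums below we may move the point at which $\phi^2$ is evaluated by a bounded multiple of $d_W$. The total error is at most $C$.

\emph{Step 1.} We show that
\begin{equation}\label{step1}
\mathbf a\le C_K\mathbf b+C .
\end{equation}
We have $w_W\le\Lambda(W,W')^2(d_W/d_{W'})^\ga w_{W'}$. For fixed $W'$ and $j\ge0$, the sum of $\Lambda(W,W')^{-n-1}$ over the cubes $W$ with $2^j\le d_W/d_{W'}<2^{j+1}$ is at most $c$. Hence
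\[
\sum_W\cK(W,W')w_W\le c\sum_{j\ge0}2^{-j\sigma/2}w_{W'}\le c\,w_{W'} .
\]
If $W$ is flat and $B_W$ meets $W'$, then $w_W\le c\,w_{W'}$, $d_W\approx d_{W'}/K$, and $|y_W-y_{W'}|\le c\,d_{W'}$. So there are at most $cK^n$ such $W$ for a given $W'$.

Multiply the inequalities in Lemmas \ref{nonflat} and \ref{flatlemma} by $\phi(y_W)^2w_W$ and sum. These lemmas apply if $R$ is large in terms of $k,K,R_1$. Each $b_{W'}$ occurs boundedly often and with comparable weights, the bounds depending on $k$ and $K$. We obtain
\[
\mathbf a\le c\,(\tau+K^{-1})\,\mathbf a+C(k,K)\,\mathbf b+C .
\]
Since $\mathbf a<\infty$, this gives \eqref{step1} for a small structural $\tau$ and large $K$.

\emph{Step 2.} We show that, if $(n-p)^+\le\ga/c$, then
\begin{equation}\label{step2}
\mathbf b+\frac1t\int_{\{0<u<t\}}\phi^2g^{-\ga}|\nabla u|^pdx\le c\,\ga\,\mathbf a+C .
\end{equation}
Set $v=-\infty$ where $\nabla u=0$, and let $\tilde v=\max\{v,\log g-c_2\}$. By \eqref{flat} we can choose the structural constant $c_2$ so that $\tilde v=v$ on flat cubes. Then $e^{\tilde v}\approx g$ everywhere, and by Lemma \ref{interior}
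\begin{equation}\label{vtilde}
u_Wg_W^{p-2}\int_W|\nabla\tilde v|^2dx\le c\,a_W,\qquad g_W^{p-1}\int_W|\nabla\tilde v|\,dx\le c\,M_W .
\end{equation}
For $s>0$ define $\chi$ by $\chi(0)=0$ and $\chi'(y)=\min\{1,(y-s)^+/t\}$. We write $\chi,\chi',\chi''$ also for the compositions of these functions with $u$. Then $\chi\phi^2$ has compact support in $O$. Take $\theta$ less than the minimum of $\tilde v$ on this support, and put
\[
v_\theta=\max\{v,\theta\},\qquad\omega=e^{\ga v_\theta-2\ga\tilde v}.
\]
On this support $\omega\le e^{-\ga\tilde v}$, with equality in flat cubes. The constants below do not depend on $s$ or $\theta$.

Test the inequality of Lemma \ref{subsol} with $\chi\phi^2\omega\min\{1,j(v-\theta)^+\}$. The term in which the last factor is differentiated has a favorable sign. Drop it and let $j\to\infty$. Using $\cB\nabla u=(p-1)X$ and the restriction on $n-p$, we get
\begin{multline*}
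\int_{\{v>\theta\}}\chi\phi^2\omega\Big(c^{-1}|\nabla u|^p|P|^2+\frac\ga2|\nabla v|_{\cB}^2\Big)dx\le-(p-1)\int\chi'\phi^2\omega\langle X,\nabla v_\theta\rangle dx\\
+2\ga\int\chi\phi^2\omega\langle\cB\nabla v_\theta,\nabla\tilde v\rangle dx-2\int\chi\phi\,\omega\langle\cB\nabla v_\theta,\nabla\phi\rangle dx=I_1+I_2+I_3 .
\end{multline*}
By Young's inequality, \eqref{vtilde}, and \eqref{apriori},
\[
I_2+I_3-\frac\ga2\int\chi\phi^2\omega|\nabla v_\theta|_{\cB}^2dx\le\int_{O^*}\chi\,\omega\Big(4\ga\phi^2|\nabla\tilde v|_{\cB}^2+\frac4\ga|\nabla\phi|_{\cB}^2\Big)dx\le c\,\ga\,\mathbf a+C .
\]
To treat $I_1$, put $\Psi=\ga^{-1}(2e^{-\ga\tilde v}-\omega)\approx\ga^{-1}g^{-\ga}$. Then
\[
-\omega\nabla v_\theta=\nabla\Psi+2(e^{-\ga\tilde v}-\omega)\nabla\tilde v .
\]
The last term vanishes in flat cubes. In the other cubes,
\[
(e^{-\ga\tilde v}-\omega)|X|\le c\,\ga\,g^{p-1-\ga}(\tilde v-v)e^{-(p-1)(\tilde v-v)}\le c\,\ga\,g^{p-1-\ga}.
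\]
By \eqref{vtilde}, this term contributes at most $c\ga\mathbf a+C$ to $I_1$. Since $\nabla\cdot X=0$ in $O$,
\begin{align*}
\int\chi'\phi^2\langle X,\nabla\Psi\rangle dx&=-\int\Psi\big(p\,\chi''\phi^2f(\nabla u)+2\chi'\phi\langle X,\nabla\phi\rangle\big)dx\\
&\le-\frac1{ct}\int_{\{s<u<s+t\}}\phi^2g^{-\ga}|\nabla u|^pdx+C .
\end{align*}
Finally, $\omega\ge e^{-\ga\tilde v}e^{2(v-\tilde v)}\ge c^{-1}g^{-\ga-2}|\nabla u|^2$, and $\chi$ increases as $s\to0$ to a function which is at least $\frac12u\min\{1,u/t\}$. Letting $\theta\to-\infty$ and then $s\to0$, we obtain \eqref{step2} from Fatou's lemma.

Now choose $\ga$ so small that \eqref{step1} and \eqref{step2} give $\mathbf a\le\frac12\mathbf a+C$. Then choose $\delta_0\le\ga/c$, with $\delta_0\le\delta_1$ in case (b). By \eqref{apriori}, $\mathbf a$ is bounded independently of $t$. The first assertion follows on letting $t\to0$, and the second follows from \eqref{step2}.
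\end{proof}

Lemma \ref{weighted} is quadratic in $D^2u$. To count the changes of $\nabla u$ along a curve we need the following linear estimate.

\begin{lemma}\label{cutoff}
Let $\ep>0$ be sufficiently small, and let $K$ be sufficiently large in terms of $\ep$ and the structure. Under the assumptions of Lemma \ref{weighted}, there are a countable set $\mathcal V\subset\R^n\setminus\{0\}$ and locally Lipschitz functions $\xi_e:O\to[0,1]$, $e\in\mathcal V$, with the following properties.
\begin{itemize}
\item[(i)] If $y\in B(0,1)$ lies in a flat cube, then $\xi_e(y)=1$ for some $e$.
\item[(ii)] Where $\xi_e>0$ we have $|\nabla u-e|\le5\ep|e|$ and $g\approx|e|$, with constants independent of $\ep$.
\item[(iii)] $\sum_{e\in\mathcal V}|e|^{p-1-\ga}\int_O|\nabla\xi_e|\,dx<\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose $\mathcal V$ so that each $\eta\ne0$ satisfies $|\eta-e|\le\ep|e|$ for some $e\in\mathcal V$, and each shell $\{s\le|\eta|\le2s\}$ contains at most $C(n,\ep)$ points of $\mathcal V$. Fix $e\in\mathcal V$. Until the last paragraph we replace $u$ by $u/|e|$, so that $|e|=1$.

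\emph{Cells.} Let $N=Df(e)/|Df(e)|$, so that $\langle N,e\rangle\ge1/c$. Let $\pi$ be the orthogonal projection onto $N^\perp$. The map $\Pi=(\pi,u)$ is a local diffeomorphism on $\{\langle\nabla u,N\rangle>0\}$. A \emph{box} is a set $I\times[\ell,2\ell]$, where $I\subset N^\perp$ is a closed dyadic cube of side $\ell$. A \emph{cell} $Q$ is a compact subset of $\{\langle\nabla u,N\rangle>0\}$ which $\Pi$ maps homeomorphically onto a box. We call $I$ its base and write $\ell_Q=\ell$.

Distinct cells are \emph{neighbors} if they meet. Two continuous right inverses of a local homeomorphism on a connected set coincide if they agree at one point. So distinct cells have disjoint interiors, neighbors lie over different boxes, and a cell has at most one neighbor over each box. A neighbor $Q'$ of $Q$ is a \emph{child} of $Q$, and $Q$ is its \emph{parent}, if the base of $Q'$ is a dyadic child of the base of $Q$.

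Call $y$ \emph{good} if it lies in a flat cube $W$ and $|\nabla u(y)-e|\le4\ep$. On the convex set $D_W$ we then have
\begin{equation}\label{osc}
|\nabla u-\nabla u(y)|\le3K^{-3}\le\ep .
\end{equation}
So $\Pi$ is bi-Lipschitz on $D_W$ with a structural constant. If $K$ is large, $\Pi(D_W')$ contains each box containing $\Pi(y)$, together with all boxes touching it. To see this, apply the intermediate value theorem on the segments parallel to $N$ along which $l_W/u_W$ runs from $1/10$ to $10$.

Thus every good point lies in a cell. A cell $Q$ containing a good point has a neighbor over each box touching its own. The union $Q^*$ of $Q$ and its neighbors lies in $D_W'$ and contains the $\ell_Q/c_3$ neighborhood of $Q$, with $c_3$ structural. By \eqref{flat} and \eqref{osc},
\begin{equation}\label{star}
|\nabla u-e|\le5\ep\ \text{ and }\ d\approx u\approx\ell_Q\ \text{ on }Q^*,\qquad\int_{Q^*}|D^2u|\,dx\le cK^{-3}\ell_Q^m .
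\end{equation}

Call a cell \emph{initial} if it contains a good point $y\in B(0,1)$ with $|\nabla u(y)-e|\le\ep$. Let $\cS$ be the smallest family which contains the initial cells and, with each of its members, all children of that member that contain a good point. For $Q\in\cS$ we have $\ell_Q\le c$ and, on summing a geometric series, $Q^*\subset B(0,R_1/2)$ with $R_1$ structural. This fixes $R_1$. The family $\cS_j=\{Q\in\cS:\ell_Q\ge2^{-j}\}$ is finite. Put
\[
\xi^j_e=\max_{Q\in\cS_j}\big(1-c_3\,d(\cdot,Q)/\ell_Q\big)^+,\qquad\xi_e=\lim_{j\to\infty}\xi_e^j,
\]
an empty maximum being zero. On each compact subset of $O$ the sequence is eventually constant. Properties (i) and (ii) are now clear.

\emph{The boundary of $\cS_j$.} Let $\mathcal T$ consist of the members of $\cS_j$ whose parent is not in $\cS_j$. These cells are initial. Let $\mathcal F$ consist of the cells outside $\cS_j$ whose parent is in $\cS_j$. Each member of $\cS_j$ has $2^m$ children, so
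\[
\Sigma:=\sum_{Q\in\mathcal T}\ell_Q^m=\sum_{Q\in\mathcal F}\ell_Q^m .
\]
Let $\mathcal E$ consist of the members of $\cS_j$ that have a neighbor outside $\cS_j$. We claim that
\begin{equation}\label{edge}
\sum_{Q\in\mathcal E}\ell_Q^m\le c\,\Sigma .
\end{equation}

Call $(Q,Q')$ a \emph{border pair} if these cells are neighbors of equal size, $Q\in\cS_j$, and $Q'\notin\cS_j$. If $Q\notin\mathcal T$ and $Q'\notin\mathcal F$, then their parents, both of which lie in $Q^*$, again form a border pair. So after some number $i\ge0$ of steps we reach a border pair with a member $T\in\mathcal T\cup\mathcal F$. One of $Q,Q'$ is an $i$th generation descendant of $T$ whose base touches the boundary of the base of $T$. There are at most $c\,2^{i(m-1)}$ such descendants. Hence the sum of $\ell_Q^m$ over all border pairs is at most $c\sum_T\sum_i2^{-i}\ell_T^m\le c\Sigma$.

Suppose next that $Q\in\cS_j$ has a neighbor $Q'\notin\cS_j$ of a different size. Let $Q''$ be the parent or a child of $Q$ which has the size of $Q'$ and meets it. Then $Q\in\mathcal T$, or $Q''\in\mathcal F$, or $(Q'',Q')$ is a border pair. This proves \eqref{edge}.

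Let $G$ be the union of the cells of $\cS_j$. The set $\{\xi_e^j>0\}\setminus G$ is covered by the sets $Q^*$, $Q\in\mathcal E$, and $|\nabla\xi_e^j|\le c/\ell_Q$ on $Q^*$. Therefore
\begin{equation}\label{gradxi}
\int|\nabla\xi_e^j|\,dx\le c\,\Sigma .
\end{equation}

\emph{The estimate of $\Sigma$.} Let $q=|\nabla u-e|^2$. By \eqref{chain}, $Lq\le c|D^2u|^2$ on the support of $\xi_e^j$. Testing with $u\xi_e^j$ gives
\[
-(p-1)\int\xi_e^j\langle X,\nabla q\rangle dx=\int u\,\xi_e^j\,Lq\,dx+\int u\langle\cB\nabla q,\nabla\xi_e^j\rangle dx .
\]
By \eqref{star} and \eqref{edge} it follows that
\begin{equation}\label{upper}
-\int_G\langle X,\nabla q\rangle dx\le c\int u\,\xi_e^j|D^2u|^2dx+cK^{-3}\Sigma .
\end{equation}

For a lower bound, apply the divergence theorem in each cell of $\cS_j$ to the continuous $W^{1,2}$ field $qX$. The faces that do not cancel are the upper faces of the cells in $\mathcal T\cup\mathcal F$ and some lateral faces of the cells in $\mathcal E$. The lateral faces are parallel to $N$, and $|X-Df(e)|\le c\ep$. So they contribute at most $c\ep^3\Sigma$ in absolute value. The flux of $X$ through the upper face of $Q$ is $(1+O(\ep))|Df(e)|\ell_Q^m$. It points out of $G$ for $Q\in\mathcal T$ and into $G$ for $Q\in\mathcal F$.

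On the cells of $\mathcal T$ we have $q\le4\ep^2$, by \eqref{osc}. Let $\Sigma'$ be the sum of $\ell_Q^m$ over those $Q\in\mathcal F$ which meet a cube that is not flat or have $\ell_Q=2^{-j-1}$. The other cells of $\mathcal F$ are covered by flat cubes and contain no good point, so $q>16\ep^2$ on them. Thus
\[
-\int_G\langle X,\nabla q\rangle dx\ge|Df(e)|\,\ep^2\big(15(\Sigma-\Sigma')-5\Sigma\big)-c\ep^3\Sigma .
\]
For small $\ep$ and $K\ge1/\ep$, this and \eqref{upper} yield
\begin{equation}\label{Sigma}
\Sigma\le c\,\Sigma'+c\,\ep^{-2}\int u\,\xi_e^j|D^2u|^2dx .
\end{equation}

\emph{Summation.} We now undo the normalization. Given $t>0$, choose $j=j(e,t)$ with $t/4<2^{-j}|e|\le t/2$. The cells of $\mathcal F$ have disjoint interiors and volume $\approx\ell_Q^n$. Each Whitney cube meets at most $c$ of them, and those with $\ell_Q=2^{-j-1}$ lie in $\{u<t\}$. So \eqref{star}, \eqref{gradxi}, and \eqref{Sigma} give
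\[
|e|^{p-1-\ga}\int|\nabla\xi_e^{j}|\,dx\le c\,\ep^{-2}\sum_{\substack{W\subset B(0,R_1)\\ g_W\approx|e|}}g_W^{-\ga}a_W+\frac ct\int_{B(0,R_1)\cap\{0<u<t,\ g\approx|e|\}}g^{-\ga}|\nabla u|^pdx .
\]
By Lemma \ref{weighted}, the sum of the right side over $e\in\mathcal V$ is bounded independently of $t$. Letting $t\to0$ and using Fatou's lemma, we obtain (iii).
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof1}

We first prove a geometric proposition, and then check its hypothesis along flow lines of $X$.

Let $\nu$ be a finite Borel measure carried by a compact set $Z\subset\R^n$, and fix $A\ge2$. For $x\in Z$, $0\le s<r$, and $\theta>0$, call $[s,r]$ a \emph{$\theta$-interval at $x$} if
\begin{equation}\label{dens}
\nu(B(x,t))\ge\theta t^m\qquad\text{for } s\le t\le r,
\end{equation}
and there is a unit vector $N$ such that
\begin{equation}\label{cone}
B(x+tN,t/A)\cap Z=\emptyset\qquad\text{for } As<t\le r/A .
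\end{equation}

\begin{proposition}\label{criterion}
Suppose that for $\nu$ almost every $x$ there is a sequence $r_0>r_1>\cdots$, which tends to $0$ or ends with $0$, such that $[r_{k+1},r_k]$ is a $\theta_k$-interval at $x$ and $\sum_k\theta_k^{-1/(3n)}<\infty$. Then $\nu$ is concentrated on countably many Lipschitz images of closed balls in $\R^m$.
\end{proposition}

We may assume that $\nu(Z)=1$. Until the proposition is proved, $C$ depends only on $n$ and $A$. Say that $S\subset\R^n$ has \emph{size at most $\ell$} if there is a map $G:S\to\bar B(0,\ell)\subset\R^m$ which is \emph{expanding}, that is, $|G(x)-G(y)|\ge|x-y|$. Such a set has diameter at most $2\ell$. By Kirszbraun's theorem it lies in a $1$-Lipschitz image of $\bar B(0,\ell)$.

\begin{lemma}\label{insert}
Let $S_0,\dots,S_k$ be nonempty finite sets, where $S_i$ has size at most $\ell_i>0$ and $d(S_i,S_0)\le\ell_i$. Let $\lambda$ be a probability measure on $\bigcup S_i$, and let $0<\eta\le1/10$. Then some $S'\subset\bigcup S_i$ with $\lambda(S')\ge1-\eta$ has size at most
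\[
(1+10\eta)(\ell_0+2\Delta),\qquad\text{where }\ \Delta^m=\eta^{-m-1}\sum_{i\ge1}\ell_i^m .
\]
\end{lemma}

\begin{proof}
We may assume $k\ge1$. Divide the union into clusters $T$: the single points of $S_0$, with $\ell_T=0$, and the sets $S_i\setminus\bigcup_{j<i}S_j$, $i\ge1$, with $\ell_T=\ell_i$. Omit the clusters of measure zero. Each cluster has a point $z_T\in S_0$ with $T\subset\bar B(z_T,3\ell_T)$, and an expanding map $H_T:T\to\bar B(0,\ell_T)$. Let $G:S_0\to\bar B(0,\ell_0)$ be expanding, and put $a_T=G(z_T)$.

Let $B=B(0,\Delta)\subset\R^m$. By Brenier's theorem \cite{B91}, the gradient of some convex function carries normalized Lebesgue measure on $B$ to $\sum\lambda(T)\delta_{a_T}$. Hence there are disjoint Borel sets $V_T\subset B$ with $|V_T|=\lambda(T)|B|$ and
\begin{equation}\label{monotone}
\langle a_T-a_{T'},y-y'\rangle\ge0\qquad\text{for } y\in V_T,\ y'\in V_{T'} .
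\end{equation}
Choose points $y_T\in V_T$ independently and uniformly. Discard $T$ if $|y_T-y_{T'}|<\ell_{T'}/\eta$ for some $T'\ne T$. The expected discarded mass is at most
\[
\sum_{T'}\mathbb E\sum_{T\ne T'}\frac{|V_T\cap B(y_{T'},\ell_{T'}/\eta)|}{|B|}\le\sum_{T'}\Big(\frac{\ell_{T'}}{\eta\Delta}\Big)^m\le\eta .
\]
Fix a choice with discarded mass at most $\eta$, and let $S'$ be the union of the remaining clusters. For $x\in T$ put $G'(x)=a_T+y_T+H_T(x)$. Then $|G'|\le\ell_0+2\Delta$, and $G'$ is expanding on each cluster.

Let $x\in T$ and $x'\in T'$, where $T\ne T'$ are remaining clusters. By \eqref{monotone},
\[
D:=|a_T+y_T-a_{T'}-y_{T'}|\ge\max\{|z_T-z_{T'}|,\ \ell_T/\eta,\ \ell_{T'}/\eta\}.
\]
So $|x-x'|\le(1+6\eta)D$ and $|G'(x)-G'(x')|\ge(1-2\eta)D$. Therefore $(1+10\eta)G'$ is expanding on $S'$.
\end{proof}

\begin{lemma}\label{step}
Let $S$ be a nonempty finite set of size at most $\ell$. Let $\Theta,\tau>0$ and $0<\eta\le1/10$. There are a nonempty finite set $S'$ of size at most
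\[
(1+10\eta)\big(\ell+C(\eta^{n}\Theta)^{-1/m}\big)
\]
and a Borel set $F$ with $\nu(F)\le\eta$ such that $d(x,S')\le d(x,S)$ for all $x\in Z\setminus F$. If, in addition, $[s,r]$ is a $\Theta$-interval at $x$ and $\max\{2s,\tau\}\le d(x,S)\le2r$, then
\[
d(x,S')\le\min\{d(x,S)/2,\ As+\tau\}.
\]
\end{lemma}

\begin{proof}
Write $\varrho(x)=d(x,S)$. Consider the balls $B(x,\varrho(x)/2)$ for which $\varrho(x)\ge\tau$ and $\nu(B(x,\varrho(x)/2))\ge\Theta(\varrho(x)/2)^m$. Choose a maximal disjoint family $B(z_i,\varrho_i/2)$ of them. It is finite, and $\sum\varrho_i^m\le2^m/\Theta$. If $x$ is as in the last assertion of the lemma, then $B(x,\varrho(x)/2)$ meets one of the chosen balls. Since $\varrho$ is $1$-Lipschitz, for that $i$ we have
\begin{equation}\label{near}
x\in B(z_i,2\varrho_i),\qquad\varrho_i/6\le\varrho(x)/2\le r .
\end{equation}

Cover $Z\cap B(z_i,2\varrho_i)$ by at most $C$ subsets $Z'$ of diameter at most $\varrho_i/(6A)$. Let $N'$ range over a fixed finite $1/(2A)$-net of the unit sphere, and let $\pi$ be the orthogonal projection onto $(N')^\perp$. For each $Z'$ and $N'$ define the $2A$-Lipschitz function
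\[
h(y)=\sup_{x'\in Z'}\big(\langle x',N'\rangle-2A|\pi x'-y|\big),\qquad y\in\pi(Z').
\]
Suppose that $x\in Z'$ satisfies \eqref{cone} and \eqref{near}, and that $|N-N'|\le1/(2A)$. If $x'\in Z'$ and $t=\langle x'-x,N'\rangle>As$, then $t\le r/A$. So $x'\notin B(x+tN',t/(2A))$, which means that $t\le2A|\pi x'-\pi x|$. Therefore $0\le h(\pi x)-\langle x,N'\rangle\le As$, and $x$ is within $As$ of the graph of $h$.

Let $S_i$ consist of $z_i$, a $\varrho_i/6$-net of $B(z_i,2\varrho_i)$ with at most $C$ points, and a finite $\tau$-net of each of these graphs. This set lies in $B(z_i,C\varrho_i)$. It is a union of at most $C$ sets of size at most $C\varrho_i$, because $(2A+1)\pi$ is expanding on the graph of $h$. Translating their images in $\R^m$ apart, we see that $S_i$ has size at most $C\varrho_i$. Also $d(S_i,S)\le\varrho_i$.

The set $S^+=S\cup\bigcup S_i$ satisfies the distance estimates of the lemma with no exceptional set. Let $\lambda$ be the image of $\nu$ under a Borel map sending each point to a nearest point of $S^+$. Apply Lemma \ref{insert} with $S_0=S$, and let $F$ be the preimage of $S^+\setminus S'$.
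\end{proof}

\begin{proof}[Proof of Proposition \ref{criterion}]
Fix an integer $q\ge1$ and $0<\delta<1/10$. Let $Z_q$ be the set of $x\in Z$ which have a sequence as in the statement with $r_0\ge1/q$ and $\sum\theta_k^{-1/(3n)}\le q$. It suffices to cover $Z_q$ by a Lipschitz image of a ball and a Borel set of measure at most $\delta$. Fix an integer $i_0$ with $2^{i_0-1}\ge A$, and a finite set $S^0$ with $d(\cdot,S^0)\le1/q$ on $Z$.

Let $J\ge1$. Starting from $S^0$, apply Lemma \ref{step} once for each dyadic rational in $(0,1)$ with denominator at most $2^J$, taking these numbers in increasing order. At a number whose denominator in lowest terms is $2^j$, use
\[
\tau=1/J,\qquad\eta=\delta\,4^{-j},\qquad\Theta=\big(2^j/(4qi_0)\big)^{3n}.
\]
There are $2^{j-1}$ such numbers. So the sum of all the $\eta$ is less than $\delta$, and the sum of all the $(\eta^n\Theta)^{-1/m}$ is at most $C(q,\delta,A,n)\sum_j2^{j-jn/m}<\infty$. The final set $S^J$ therefore has size at most some $\ell$ independent of $J$. The union $F_J$ of the exceptional sets satisfies $\nu(F_J)\le\delta$.

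Let $x\in Z_q$. Place consecutive half open intervals in $(0,1/2]$: first $i_0$ of length $\theta_0^{-1/(3n)}/(2qi_0)$, then $i_0$ of length $\theta_1^{-1/(3n)}/(2qi_0)$, and so on. Each interval of the $k$th group contains a dyadic rational with denominator at most $4qi_0\theta_k^{1/(3n)}$. At this number $\Theta\le\theta_k$, so $[r_{k+1},r_k]$ is a $\Theta$-interval at $x$.

Fix $k$, and let $J$ be so large that the numbers selected in groups $0,\dots,k$ all occur. Suppose $x\notin F_J$. Then the distance from $x$ to the current set never increases. We claim that after the $k$th group it is at most $\max\{2r_{k+1},\tau\}$. By induction it is at most $\max\{2r_k,\tau\}$ before this group. So the last assertion of Lemma \ref{step} applies at each selected number of the group, as long as the distance exceeds $\max\{2r_{k+1},\tau\}$. The first application makes it at most $Ar_{k+1}+\tau\le A\max\{2r_{k+1},\tau\}$, and each of the other $i_0-1$ halves it. This proves the claim. Consequently $d(x,S^J)\to0$ along any sequence of $J\to\infty$ with $x\notin F_J$.

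Choose $1$-Lipschitz maps $\Phi_J$ on $\bar B(0,\ell)$ whose images contain $S^J$. They are uniformly bounded, since $d(Z,S^J)\le1/q$. So a subsequence converges uniformly to a $1$-Lipschitz map. The image of this map contains every point of $Z_q$ outside the set $\liminf F_J$, taken along the subsequence. That set has measure at most $\delta$.
\end{proof}

We return to the setting \eqref{local}. The following is part of Smirnov's decomposition theorem \cite[Theorem C]{S94}. Let $V$ be an integrable Borel vector field on $\R^n$ whose divergence is a finite signed measure. Then there is a positive measure $\Xi$ on the simple curves $\Gamma$ of finite positive length, parametrized by arc length, with three properties:
\begin{itemize}
\item the initial points have distribution $(\nabla\cdot V)^+$;
\item $\int(\int_\Gamma\psi\,ds)\,d\Xi(\Gamma)\le\int\psi|V|\,dx$ for every Borel function $\psi\ge0$;
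\item for $\Xi$ almost every curve, $V(\Gamma)\ne0$ and $\Gamma'=V(\Gamma)/|V(\Gamma)|$ almost everywhere.
\end{itemize}

\begin{lemma}\label{lines}
Let $\psi:O\to[0,\infty]$ be a Borel function with $\int_{O\cap B(0,1)}\psi|\nabla u|^{p-1}dx<\infty$. For $\mu$ almost every $x\in B(0,1)$ there is a Lipschitz curve $\Gamma:[0,t_0]\to B(0,1)$, $0<t_0\le1$, such that $\Gamma(0)=x$, $\Gamma((0,t_0])\subset O$, $u\circ\Gamma$ is increasing,
\[
\Gamma'=X(\Gamma)/|X(\Gamma)|\ \text{ almost everywhere},\qquad\text{and}\qquad\int_0^{t_0}\psi(\Gamma(t))\,dt<\infty .
\]
\end{lemma}

\begin{proof}
Take $V=\phi X$, where $0\le\phi\in C_0^\infty(B(0,2))$ equals $1$ on $B(0,1)$. By \eqref{mu}, $\nabla\cdot V=\phi\mu+\langle X,\nabla\phi\rangle dx$. The two terms are mutually singular, so $(\nabla\cdot V)^+\ge\phi\mu$. Along almost every curve, $\psi1_{B(0,1)}$ is integrable and $u\circ\Gamma>0$ almost everywhere. Since $\langle\nabla u,X\rangle\ge0$, the continuous function $u\circ\Gamma$ increases wherever it is positive. Hence it is positive for all $t>0$. Now take an initial arc of the curve.
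\end{proof}

We can now prove Theorem \ref{main}. Let $\ep$ be a small structural constant, subject to one further restriction below. Choose $K$, then $\ga$ and $\delta_0$, and then $R$, so that Lemmas \ref{weighted} and \ref{cutoff} hold. Put
\[
\psi=\sum_{e\in\mathcal V}|e|^{-\ga}|\nabla\xi_e|+\sum_{W\subset B(0,R_1)\text{ not flat}}g_W^{-\ga}d_W^{-1}\,1_{B(y_W,d_W/2)},
\]
with $\psi=\infty$ on the null set where some $\xi_e$ is not differentiable. By those two lemmas, $\psi$ satisfies the hypothesis of Lemma \ref{lines}. Fix $x\in\partial O\cap B(0,1)$ with a curve $\Gamma$ as in that lemma.

We cut $\Gamma$ at times $t_0>t_1>\cdots$. Given $t_i>0$, let $y_i=\Gamma(t_i)$ and $g_i=g(y_i)$.

If $y_i$ lies in no flat cube, put $t_{i+1}=t_i-d(y_i)/10$. Since $d(y_i)\le t_i$, we have $t_{i+1}\ge t_i/2$. The arc between these times lies in $B(y_W,d_W/2)$ for any cube $W\ni y_i$. Hence
\begin{equation}\label{cost}
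\int_{t_{i+1}}^{t_i}\psi(\Gamma(t))\,dt\ge c^{-1}g_i^{-\ga},
\end{equation}
and, by Harnack's inequality,
\begin{equation}\label{growth}
u(\Gamma(t))\ge c^{-1}g_i\,(t-t_{i+1})\qquad\text{for } t_{i+1}\le t\le t_i .
\end{equation}

If $y_i$ lies in a flat cube, choose $e$ with $\xi_e(y_i)=1$. Let $t_{i+1}$ be the largest $t\in(0,t_i)$ with $\xi_e(\Gamma(t))=0$. If there is none, put $t_{i+1}=0$ and stop. Since $g_i\approx|e|$, \eqref{cost} holds unless $t_{i+1}=0$. Let $N=Df(e)/|Df(e)|$. By Lemma \ref{cutoff}(ii), almost everywhere on $(t_{i+1},t_i)$ we have $(u\circ\Gamma)'\approx|e|$ and $|\Gamma'-N|\le c\ep$. So \eqref{growth} holds again, and on this interval
\[
d(\Gamma(t))\ge c^{-1}(t-t_{i+1}),\qquad|\Gamma(t)-x-tN|\le2t_{i+1}+c\,\ep\,t .
\]
The constants here do not depend on $\ep$. If $\ep$ is small enough, it follows that, with $c_4$ structural,
\begin{equation}\label{truecone}
B(x+tN,t/c_4)\subset O\qquad\text{for } c_4t_{i+1}<t\le t_i .
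\end{equation}

By \eqref{cost}, $\sum g_i^{-\ga}<\infty$. Since $g$ is bounded on $\Gamma([t,t_0])$ for each $t>0$, the sequence $t_i$ tends to $0$ or ends with $0$.

We next group the arcs. Let $i(0)=0$, and let $i(k+1)$ be the first index with $t_{i(k+1)}\le t_{i(k)}/2$. Put
\[
s_k=t_{i(k)},\qquad G_k^{-1}=\sum_{i(k)\le i<i(k+1)}g_i^{-1}.
\]
Then $\sum G_k^{-\ga}\le\sum g_i^{-\ga}<\infty$. Let $s_{k+1}\le t\le s_k$. By \eqref{growth} and the monotonicity of $u\circ\Gamma$, each set $[t_{i+1},t_i]\cap[s_{k+1},t]$ has length at most $c\,u(\Gamma(t))/g_i$. Summing over $i$ gives
\[
u(\Gamma(t))\ge c^{-1}G_k\,(t-s_{k+1}).
\]
Since $\Gamma(t)\in\bar B(x,t)$, Lemma \ref{boundary}(ii) yields $\mu(B(x,2t))\ge C^{-1}G_k^{p-1}t^m$ for $2s_{k+1}\le t\le s_k$. This range includes $t=s_k$, so
\[
\mu(B(x,t))\ge\theta_kt^m\quad\text{for } 4s_{k+1}\le t\le4s_k,\qquad\text{where }\theta_k=C^{-1}G_k^{p-1}.
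\]
As $\ga\le1/(3n)$ and $p>2$, we have $\sum\theta_k^{-1/(3n)}<\infty$.

Let $Z=\partial O\cap\bar B(0,5)$, $\nu=\mu|_Z$, $A=\max\{c_4,8\}$, and $r_k=4s_k$. The last arc of the $k$th group has $t_i>s_k/2$ and $t_{i+1}=s_{k+1}$. If it is of the first kind, then $r_{k+1}>r_k/4$ and \eqref{cone} is vacuous for $[r_{k+1},r_k]$. If it is of the second kind, \eqref{cone} follows from \eqref{truecone}. So $[r_{k+1},r_k]$ is a $\theta_k$-interval at $x$. Thus $\mu$ almost every point of $B(0,1)$ belongs to one of the sets $Z_q$ covered in the proof of Proposition \ref{criterion}. It follows that $\mu|_{B(0,1)}$ is concentrated on countably many Lipschitz images of balls.

Returning to the original coordinates, we cover $\partial O\cap B(\hat z,\rho)$ by countably many such neighborhoods. Then $\mu_f$ is concentrated on $\bigcup_j\Phi_j(E_j)$, where the sets $E_j\subset\R^{n-1}$ are bounded and the maps $\Phi_j:E_j\to B(\hat z,\rho)$ are $1$-Lipschitz. Translate the $E_j$ so that their mutual distances exceed $2\rho$. The $\Phi_j$ then form a single $1$-Lipschitz map, which extends to $\R^{n-1}$ by Kirszbraun's theorem. This proves Theorem \ref{main}. \qed

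\section{Proof of Theorem \ref{examples}}\label{proof2}

In this section $c$ depends only on $n,p,c_*$.

\subsection{The case $1<p\le n$}
For $0<s<1$ let
\[
\kappa(s)=\int_s^1t^{\frac{p-n}{p-1}}\,\frac{dt}t .
\]
Then $\kappa(s)\to\infty$ as $s\to0$, and $\Cp_p(\bar B(0,s),B(0,1))$ is a constant multiple of $\kappa(s)^{1-p}$.

Generation $0$ is the closed cube of side $\ell_0=1/2$ centered at the origin. Divide each cube of generation $j$ into $N_j^n$ cubes of side $\varrho_j=\ell_j/N_j$. In each of these keep the concentric closed cube of side $\ell_{j+1}$, where
\begin{equation}\label{sides}
\kappa(\ell_{j+1})=\tfrac12N_j^{\frac n{p-1}}\kappa(\ell_j).
\end{equation}
We take $N_j$ odd, with $N_j\ge\ell_j^{-n}$, and so large that $\ell_{j+1}<\varrho_j/10$. This is possible because $\kappa(\ell_j/(10N))=o(N^{n/(p-1)})$ as $N\to\infty$. Let $\mathcal C$ be the resulting Cantor set. It contains the origin.

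We first show that every point of $\mathcal C$ is regular. Fix a cube $Q$ of generation $j$. For $i\ge j$, let $n_i$ be the number of cubes of generation $i$ in $Q$. Let $\nu$ be the probability measure on $\mathcal C\cap Q$ which gives each of them mass $1/n_i$. Then
\[
\nu(B(x,t))\le\frac c{n_i}\Big(\frac t{\ell_i}\Big)^n\ \text{ if }\varrho_i\le t\le\ell_i,\qquad\nu(B(x,t))\le\frac c{n_{i+1}}\ \text{ if }\ell_{i+1}\le t\le\varrho_i .
\]
By \eqref{sides}, $n_i^{-1/(p-1)}\kappa(\ell_i)=2^{j-i}\kappa(\ell_j)$. Hence, for every $x$,
\[
\mathbf W(x):=\int_0^1\big(t^{p-n}\nu(B(x,t))\big)^{\frac1{p-1}}\frac{dt}t\le c\sum_{i\ge j}n_i^{-\frac1{p-1}}\kappa(\ell_i)\le c\,\kappa(\ell_j).
\]
Wolff's inequality \cite{HW83} states that $|\int\phi\,d\nu|\le c\|\phi\|_{W^{1,p}}(\int\mathbf W\,d\nu)^{(p-1)/p}$ for $\phi\in C_0^\infty(\R^n)$. With Poincar\'e's inequality it gives $\Cp_p(\mathcal C\cap Q,B(0,n))\ge c^{-1}\kappa(\ell_j)^{1-p}$. So for $x\in\mathcal C$ and large $j$,
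\[
\int_{\sqrt n\,\ell_j}^{\sqrt{\ell_j}}\Big(\frac{\Cp_p(\mathcal C\cap\bar B(x,t),B(x,2t))}{t^{n-p}}\Big)^{\frac1{p-1}}\frac{dt}t\ge\frac{\kappa(\sqrt n\,\ell_j)-\kappa(\sqrt{\ell_j})}{c\,\kappa(\ell_j)}\ge\frac1c .
\]
Thus the Wiener integral diverges at $x$, and $x$ is regular for \eqref{pde} by \cite{GZ77}.

Let $u$ be the variational solution to \eqref{pde} in $B(0,n)\setminus\mathcal C$ with boundary values $1$ on $\partial B(0,n)$ and $0$ on $\mathcal C$. These values are taken continuously, and $0<u\le1$ in this connected open set. The measure $\mu_f$ is not zero, since otherwise $u$ would be a solution in the whole ball and hence identically $1$.

For $0\le\phi\in C_0^\infty(B(0,n))$, Caccioppoli's inequality gives $\int\phi^p|\nabla u|^pdx\le c\int|\nabla\phi|^pdx$. Then \eqref{mu} and H\"older's inequality give $\int\phi^pd\mu_f\le c\int|\nabla\phi|^pdx$. So for large $j$, each cube $Q$ of generation $j+1$ satisfies
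\[
\mu_f(Q)\le c\,\Cp_p(Q,B(0,n))\le c\,\kappa(\ell_{j+1})^{1-p}\le c\,N_j^{-n}.
\]
A Lipschitz image $F$ of a bounded subset of $\R^{n-1}$ can be covered by $C\varrho_j^{1-n}$ balls of radius $\varrho_j$, with $C$ independent of $j$. Each of these balls meets at most $c$ cubes of generation $j+1$. Therefore
\[
\mu_f(F)\le C\varrho_j^{1-n}N_j^{-n}=C\ell_j^{1-n}N_j^{-1}\le C\ell_j\to0 .
\]
This proves (i).

\subsection{The case $p=n=2$}
Let $O$ be the domain bounded by the von Koch snowflake, let $u$ be a Green's function of $O$, and let $B(\hat z,\rho)$ be centered on $\partial O$ and stay away from the pole. The boundary is a continuum, so \eqref{fat} holds. In this ball $\mu_f$ is a positive multiple of harmonic measure, which for the snowflake is concentrated on a set of zero length \cite[Chapter VI]{GM05}. By the theorem of Bishop and Jones \cite{BJ90}, a zero length subset of a rectifiable curve has zero harmonic measure in every simply connected domain. Hence $\mu_f$ vanishes on every rectifiable curve. This proves (ii). \qed

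\begin{thebibliography}{HLMN17}

\bibitem[ALV15]{ALV15} M. Akman, J. Lewis, and A. Vogel, \emph{Hausdorff dimension and $\sigma$ finiteness of $p$ harmonic measures in space when $p\ge n$}, Nonlinear Anal. \textbf{129} (2015), 198--216.

\bibitem[ALV17]{ALV17} M. Akman, J. Lewis, and A. Vogel, \emph{$\sigma$-finiteness of elliptic measures for quasilinear elliptic PDE in space}, Adv. Math. \textbf{309} (2017), 512--557; arXiv:1509.07068.

\bibitem[AHM+16]{AHM16} J. Azzam, S. Hofmann, J. M. Martell, S. Mayboroda, M. Mourgoglou, X. Tolsa, and A. Volberg, \emph{Rectifiability of harmonic measure}, Geom. Funct. Anal. \textbf{26} (2016), 703--728.

\bibitem[BS17]{BS17} M. Badger and R. Schul, \emph{Multiscale analysis of 1-rectifiable measures II: characterizations}, Anal. Geom. Metr. Spaces \textbf{5} (2017), 1--39.

\bibitem[BS25]{BS25} M. Badger and R. Schul, \emph{Square packings and rectifiable doubling measures}, Discrete Anal. (2025), Paper No. 3.

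\bibitem[BK24]{BK24} R. Balka and T. Keleti, \emph{Lipschitz images and dimensions}, Adv. Math. \textbf{446} (2024), 109669.

\bibitem[BJ90]{BJ90} C. J. Bishop and P. W. Jones, \emph{Harmonic measure and arclength}, Ann. of Math. \textbf{132} (1990), 511--547.

\bibitem[B91]{B91} Y. Brenier, \emph{Polar factorization and monotone rearrangement of vector-valued functions}, Comm. Pure Appl. Math. \textbf{44} (1991), 375--417.

\bibitem[D80]{D80} B. E. J. Dahlberg, \emph{Approximation of harmonic functions}, Ann. Inst. Fourier \textbf{30} (1980), 97--107.

\bibitem[EL91]{EL91} A. Eremenko and J. Lewis, \emph{Uniform limits of certain $A$-harmonic functions with applications to quasiregular mappings}, Ann. Acad. Sci. Fenn. Ser. A I Math. \textbf{16} (1991), 361--375.

\bibitem[GZ77]{GZ77} R. Gariepy and W. P. Ziemer, \emph{A regularity condition at the boundary for solutions of quasilinear elliptic equations}, Arch. Rational Mech. Anal. \textbf{67} (1977), 25--39.

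\bibitem[GM05]{GM05} J. B. Garnett and D. E. Marshall, \emph{Harmonic measure}, Cambridge University Press, 2005.

\bibitem[G26]{G26} I. Guill\'en-Mola, \emph{On the packing-dimension analogue of Bourgain's constant}, arXiv:2611.16945.

\bibitem[HW83]{HW83} L. I. Hedberg and T. H. Wolff, \emph{Thin sets in nonlinear potential theory}, Ann. Inst. Fourier \textbf{33} (1983), 161--187.

\bibitem[HKM06]{HKM06} J. Heinonen, T. Kilpel\"ainen, and O. Martio, \emph{Nonlinear potential theory of degenerate elliptic equations}, Dover, 2006.

\bibitem[HLMN17]{HLMN17} S. Hofmann, P. Le, J. M. Martell, and K. Nystr\"om, \emph{The weak-$A_\infty$ property of harmonic and $p$-harmonic measures implies uniform rectifiability}, Anal. PDE \textbf{10} (2017), 513--558.

\bibitem[HMM16]{HMM16} S. Hofmann, J. M. Martell, and S. Mayboroda, \emph{Uniform rectifiability, Carleson measure estimates, and approximation of harmonic functions}, Duke Math. J. \textbf{165} (2016), 2331--2389.

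\bibitem[JW88]{JW88} P. W. Jones and T. H. Wolff, \emph{Hausdorff dimension of harmonic measures in the plane}, Acta Math. \textbf{161} (1988), 131--144.

\bibitem[L88]{L88} J. Lewis, \emph{Uniformly fat sets}, Trans. Amer. Math. Soc. \textbf{308} (1988), 177--196.

\bibitem[L15]{L15} J. Lewis, \emph{$p$ harmonic measure in simply connected domains revisited}, Trans. Amer. Math. Soc. \textbf{367} (2015), 1543--1583.

\bibitem[LNV13]{LNV13} J. Lewis, K. Nystr\"om, and A. Vogel, \emph{On the dimension of $p$-harmonic measure in space}, J. Eur. Math. Soc. \textbf{15} (2013), 2197--2256.

\bibitem[M85]{M85} N. G. Makarov, \emph{On the distortion of boundary sets under conformal mappings}, Proc. London Math. Soc. \textbf{51} (1985), 369--384.

\bibitem[MM88]{MM88} M. A. Mart\'in and P. Mattila, \emph{$k$-dimensional regularity classifications for $s$-fractals}, Trans. Amer. Math. Soc. \textbf{305} (1988), 293--315.

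\bibitem[N66]{N66} J. Ne\v cas, \emph{Sur les normes \'equivalentes dans $W^{(k)}_p(\Omega)$ et sur la coercitivit\'e des formes formellement positives}, in \'Equations aux d\'eriv\'ees partielles, Presses de l'Universit\'e de Montr\'eal, 1966.

\bibitem[Se64]{Se64} J. Serrin, \emph{Local behavior of solutions of quasi-linear equations}, Acta Math. \textbf{111} (1964), 247--302.

\bibitem[S94]{S94} S. K. Smirnov, \emph{Decomposition of solenoidal vector charges into elementary solenoids, and the structure of normal one-dimensional flows}, St. Petersburg Math. J. \textbf{5} (1994), 841--867.

\bibitem[T84]{T84} P. Tolksdorf, \emph{Regularity for a more general class of quasilinear elliptic equations}, J. Differential Equations \textbf{51} (1984), 126--150.

\bibitem[W93]{W93} T. H. Wolff, \emph{Plane harmonic measures live on sets of $\sigma$-finite length}, Ark. Mat. \textbf{31} (1993), 137--172.

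\bibitem[W95]{W95} T. H. Wolff, \emph{Counterexamples with harmonic gradients in $\R^3$}, in Essays on Fourier analysis in honor of Elias M. Stein, Princeton University Press, 1995, 321--384.

\end{thebibliography}

\end{document}
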